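\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\AC}{\mathsf{AC}}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\forces}{\mathrel{\Vdash}}
\newcommand{\res}{\mathbin{\upharpoonright}}
\newcommand{\tup}[1]{\langle#1\rangle}

\title{Intermediate models and the seventh dichotomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
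\begin{abstract}
The seventh dichotomy of Hjorth and Kechris states that a Borel orbit equivalence relation of a closed subgroup of $S_\infty$ is either essentially countable or embeds $E_3=E_0^{\mathbb N}$, provided that the group has a two-sided invariant metric. We remove this proviso: the dichotomy holds for every Borel equivalence relation which is classifiable by countable structures. The proof analyses the intermediate model $V(T)$ generated by a complete invariant $T$. It shows that the relation is essentially countable exactly when all of these models satisfy the Axiom of Choice.
\end{abstract}
\maketitle

\section{Introduction}
Harrington, Kechris and Louveau \cite{HKL90} proved that a Borel equivalence relation either has real numbers as complete invariants, or contains a copy of $E_0$, the relation of eventual equality on $2^\omega$. So a single relation accounts for every failure of this kind of classification. The next kind is \emph{essential countability}, that is, reducibility to a Borel equivalence relation with countable classes. The standard obstruction here is $E_3$, the product of countably many copies of $E_0$.

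Hjorth and Kechris \cite{HK97,HK01} showed that $E_3$ is the only obstruction for Borel orbit equivalence relations of those closed subgroups of $S_\infty$ which admit a two-sided invariant metric. This is their \emph{seventh dichotomy}. The hypothesis on the metric excludes $S_\infty$ itself, and with it the isomorphism relation of a general class of countable structures. The problem of removing it goes back to \cite{HK97}, and to our knowledge every later version of the dichotomy retains it. We solve this problem.

\begin{theorem*}
Let $E$ be a Borel equivalence relation on a Polish space which is classifiable by countable structures. Then exactly one of the following holds.
\begin{enumerate}
\item $E$ is essentially countable.
\item There is a continuous embedding of $E_3$ into $E$.
\end{enumerate}
\end{theorem*}

The method resembles the proof of the Kinna--Wagner Conjecture by Karagila and Schilhan \cite{KS}. To decide when an intermediate model is generated by one set, they climb a transfinite hierarchy inside it. They keep the hierarchy under control by projecting the forcing onto the subalgebra generated by the set at hand, so that each new level is represented inside a set of bounded size \cite[Lemma~4.5, Theorem~4.6]{KS}. We use a hierarchy and a projection for the model $V(T)$, where $T$ is a transitive set serving as the invariant of a generic point. The projected forcing consists of infinitary formulas, and each level of our hierarchy is again described by one of these formulas. This is what lets us use the hierarchy in a fusion argument. The hierarchy itself is not that of iterated power sets. It is modelled on Deissler's rank \cite{Deissler}.

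In Section~\ref{sec:choice} we show that if $E$ is not essentially countable, then the Axiom of Choice fails in some $V(T)$. In Section~\ref{sec:proof} we turn any such failure into an embedding of $E_3$, in one way if the hierarchy exhausts $T$ and in another if it does not. Section~\ref{sec:general} collects the resulting equivalences and some consequences.

\section{Preliminaries}
We work in $\ZFC$. A \emph{reduction} of $E$ to $F$ is a map $f$ with $y\mathrel Ey'\iff f(y)\mathrel Ff(y')$. It is an \emph{embedding} if it is injective, and a map satisfying only the forward implication is a \emph{homomorphism}. A relation is \emph{classifiable by countable structures} if it is Borel reducible to isomorphism of structures on $\omega$ in a countable language. This includes all orbit equivalence relations of Borel actions of closed subgroups of $S_\infty$ \cite{BK}.

We view $E_3$ as a relation on $2^{\omega\times\omega}$. The $n$th \emph{column} of $z$ is $z_n=z(n,\cdot)$, and $z\mathrel{E_3}z'$ if for every $n$ the columns $z_n$ and $z'_n$ differ in finitely many places. It is well known that $E_3$ is not essentially countable \cite{HK01}.

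From now on $E$ is a Borel equivalence relation on a Polish space $Y$, classifiable by countable structures.

\subsection{Invariants and the models they generate}
Let $X$ be the Polish space of binary relations on $\omega$. If $x\in X$ is extensional and well-founded, we write $\varepsilon_x\colon\omega\to T_x$ for its Mostowski collapse. The next lemma is a standard consequence of the Scott analysis, see \cite{FS,HKL98,Gao}.

\begin{lemma}\label{lem:inv}
There is a Borel map $y\mapsto x_y$ from $Y$ to $X$ such that each $x_y$ is extensional and well-founded, and $y\mathrel Ey'$ if and only if $x_y\cong x_{y'}$.
\end{lemma}
\begin{proof}
Let $f$ be a Borel reduction of $E$ to isomorphism. The pairs $(f(y),f(y'))$ with $y,y'$ inequivalent form an analytic set of non-isomorphic pairs. By boundedness, there is one $\alpha<\omega_1$ such that the two structures in each of these pairs have different Scott characteristics of level $\alpha$. Let $\tau_y$ be the level $\alpha$ characteristic of $f(y)$, viewed as a hereditarily countable set. Equality and membership between the characteristics of tuples, and the sets from which they are built, are Borel conditions on $y$, by induction on the level. So we can compute in a Borel way a relation $x_y$ isomorphic to the transitive closure of $\{\tup{\omega,\tau_y}\}$.
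\end{proof}

Fix such a map and write $T_y$ for $T_{x_y}$. Then $y\mathrel Ey'$ if and only if $T_y=T_{y'}$. By Shoenfield absoluteness this remains true in generic extensions.

For a transitive set $T$ in a generic extension, $V(T)=\bigcup_\alpha L(V_\alpha,T)$ is the least transitive model of $\ZF$ which includes $V$ and has $T$ as an element. The following is standard, and can be read off from the constructible hierarchies of the models $L(V_\alpha,T)$.

\begin{fact}\label{fact:VT}
Every element of $V(T)$ is definable in $V(T)$ from $T$, finitely many elements of $T$, and an element of $V$. Moreover, $V(T)\models\AC$ if and only if $T$ can be well-ordered in $V(T)$.
\end{fact}

\subsection{Gandy--Harrington forcing}
This is the countable forcing whose conditions are the non-empty $\Sigma^1_1$ sets, ordered by inclusion. We need the following standard facts, see \cite{HMS,Kanovei}. They relativise to any real parameter.

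\begin{fact}\label{fact:GH}\leavevmode
\begin{enumerate}
\item A generic filter consists of the $\Sigma^1_1$ sets which contain a certain point, called the generic point. Each coordinate of a generic point of a product space is generic.
\item Let $\Phi$ be a property of sets which is $\Pi^1_1$ on $\Sigma^1_1$. Every $\Sigma^1_1$ set satisfying $\Phi$ is contained in a $\Delta^1_1$ set satisfying $\Phi$, and the union of the $\Delta^1_1$ sets satisfying $\Phi$ is $\Pi^1_1$, uniformly in $\Phi$.
\end{enumerate}
\end{fact}

\section{Essential countability and the Axiom of Choice}\label{sec:choice}
\subsection{Historical background}
Hjorth and Kechris \cite{HK96} characterised the essentially countable isomorphism relations in model-theoretic terms. Hjorth \cite{Hjorth05} later proved that a Borel orbit equivalence relation of a Polish group is essentially countable unless a \emph{stormy} action embeds into it. This gives a family of obstructions, rather than a single one. The seventh dichotomy was revisited by Miller \cite{Miller} and Greb\'ik \cite{Grebik}, again for groups with a two-sided invariant metric.

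The use of the models $V(T)$ in the study of Borel reducibility is due to Shani \cite{Shani21}, who used Kinna--Wagner Principles to separate equivalence relations. We need only the lowest of these principles, which is the Axiom of Choice. The next proposition is a counterpart of Hjorth's theorem in this language. We prove it directly, since $E$ need not be an orbit equivalence relation. Its first case follows the treatment of finitely generated structures in \cite{HK96}.

\subsection{Producing a failure of choice}
\begin{proposition}\label{prop:GH}
If $E$ is not essentially countable, then there is a countable forcing which adds some $y\in Y$ such that $V(T_y)\models\lnot\AC$.
\end{proposition}
\begin{proof}
Let $Z=\{x_y\mid y\in Y\}$. Suppressing a real parameter, $Z$ is $\Sigma^1_1$. For $\bar a\in\omega^{<\omega}$ and $b\in\omega$, say that $D\subseteq X$ \emph{determines $b$ over $\bar a$} if every isomorphism between two members of $D$ which fixes $\bar a$ pointwise also fixes $b$. This property is $\Pi^1_1$ on $\Sigma^1_1$. Let $C$ be the set of all $x\in X$ for which there is $\bar a$ such that, for every $b$, some $\Delta^1_1$ set containing $x$ determines $b$ over $\bar a$. By Fact~\ref{fact:GH}(2), $C$ is $\Pi^1_1$.

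We first show that if $Z\subseteq C$, then $E$ is essentially countable. Suppose that $D$ is $\Delta^1_1$ and determines $b$ over $\bar a$. Let $\sigma(x,\bar u,v)$ state that $(x,\bar u,v)\cong(x',\bar a,b)$ for some $x'\in D$. This relation is analytic and invariant under isomorphism, and for each $(x,\bar u)$ it holds of at most one $v$. So it is disjoint from the invariant analytic relation ``$\sigma(x,\bar u,v')$ for some $v'\neq v$''. By invariant separation, some invariant Borel relation $\rho$ contains the first relation and is disjoint from the second. The map sending $(x,\bar u)$ to the unique $v$ with $\rho(x,\bar u,v)$, when there is one, is an invariant Borel partial function extending $\sigma$.

Enumerate the countably many functions obtained in this way as $\tup{f_l\mid l<\omega}$. Call $\bar u$ a \emph{base} for $x$ if every natural number is $f_l(x,\bar u)$ for some $l$. Every $x\in C$ has a base. Given a base $\bar u$, list $\omega$ in order of first appearance in $\tup{f_l(x,\bar u)\mid l<\omega}$, and let $r(x,\bar u)\in X$ be the pullback of $x$ along this list. Then $r(x,\bar u)\cong x$, and $r(x,\bar u)$ depends only on the isomorphism type of $(x,\bar u)$. Let $X_0$ be the Borel set of all $x$ such that $x=r(x,\bar u)$ for some base $\bar u$. For $x,x'\in X_0$ we have $x\cong x'$ if and only if $x'=r(x,\bar u)$ for some base $\bar u$ of $x$. So isomorphism on $X_0$ is Borel and has countable classes. The map sending $y$ to $r(x_y,\bar u)$, for the first base $\bar u$ of $x_y$, is a Borel reduction of $E$ to this relation.

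Therefore $Z\setminus C$ is a non-empty $\Sigma^1_1$ set. Let $x$ be Gandy--Harrington generic below it. In $V[x]$ we have $x=x_y$ for some $y$, and $x\notin C$. Suppose towards a contradiction that $V(T_x)\models\AC$. Applying Fact~\ref{fact:VT} to a well-ordering of $T_x$, we find $\bar a$ such that every element of $T_x$ is definable in $V(T_x)$ from $T_x$, $\varepsilon_x(\bar a)$ and an element of $V$.

Fix $b\in\omega$. Some condition $D\subseteq Z\setminus C$ with $x\in D$ forces that a particular formula, with a particular parameter from $V$, defines $\varepsilon_{\dot x}(b)$ in this way. We claim that $D$ determines $b$ over $\bar a$. Otherwise, consider the triples $(x_1,x_2,\pi)$ such that $x_1,x_2\in D$ and $\pi\colon x_1\to x_2$ is an isomorphism which fixes $\bar a$ and moves $b$. They form a non-empty $\Sigma^1_1$ set, and we take a generic triple in it. Both $x_1$ and $x_2$ are generic points of $D$. They have the same collapse, and $\varepsilon_{x_1}=\varepsilon_{x_2}\circ\pi$, so $\varepsilon_{x_1}(\bar a)=\varepsilon_{x_2}(\bar a)$. By the choice of $D$ we get $\varepsilon_{x_1}(b)=\varepsilon_{x_2}(b)$. Hence $\pi(b)=b$, a contradiction.

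By Fact~\ref{fact:GH}(2), $D$ is contained in a $\Delta^1_1$ set which determines $b$ over $\bar a$, and by absoluteness it still does so in $V[x]$. As $b$ was arbitrary, $x\in C$. This is the desired contradiction.
\end{proof}

\section{The dichotomy and its proof}\label{sec:proof}
The bulk of this section is devoted to the following theorem.

\begin{theorem}\label{thm:embed}
Suppose that in some generic extension there is $y\in Y$ such that $V(T_y)\models\lnot\AC$. Then there is a continuous embedding of $E_3$ into $E$.
\end{theorem}

Fix a forcing $\PP$ and a name $\dot y$ which is forced to be such a point. Let $\dot T$ name $T_{\dot y}$, and let $\dot\varepsilon$ name the collapsing map $\omega\to\dot T$. A \emph{generic $T$} is an interpretation of $\dot T$ by a generic filter.

\subsection{Projecting the forcing}
A \emph{formula} is an $\mathcal L_{\infty\omega}$-formula of the ground model, in the language $\{\in\}$, with finitely many free variables. Formulas are evaluated in $(T,\in)$ for generic $T$. A formula is \emph{consistent} if some condition forces that it has a solution. We say that $\varphi$ \emph{implies} $\psi$ if it is forced that every solution of $\varphi$ satisfies $\psi$.

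Up to mutual implication, $\varphi$ is determined by the Boolean values $[\![\varphi(\dot\varepsilon(\bar k))]\!]$ for tuples $\bar k$ from $\omega$. So there is a \emph{set} $\cF$ of formulas representing all of them, and we identify each formula with its representative. In particular, a conjunction or disjunction over all formulas is again a formula.

Let $\bar a$ be a finite tuple from a generic $T$. A subset of $T$ is \emph{$\bar a$-definable} if it is defined by a formula with parameters $\bar a$. Let $K_0(\bar a)$ be the set of all $b$ such that $\{b\}$ is $\bar a$-definable. It is forced that
\begin{equation}\label{eq:H}
K_0(\bar a)\neq T\quad\text{for every finite tuple }\bar a.
\end{equation}
Indeed, otherwise we could send each $b\in T$ to the first formula defining it from $\bar a$, in some ground model well-ordering of $\cF$. This would well-order $T$ in $V(T)$, contrary to Fact~\ref{fact:VT}.

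From here on we use only \eqref{eq:H}. By reflection, we may replace the ground model by a countable transitive model $M$ of a large enough finite fragment of $\ZFC$, which contains codes for $Y$ and $y\mapsto x_y$, and in which there are $\PP$ and $\dot y$ with the properties above. Formulas now belong to $M$, and genericity is over $M$.

Let $\QQ\in M$ be the set of consistent formulas in the variables $v_0,v_1,\dots$, ordered by implication. The next lemma resembles the projection in \cite[Lemma~4.5]{KS}.

\begin{lemma}\label{lem:proj}
There is a $\QQ$-name $\dot y_0\in M$ such that for every generic $H\subseteq\QQ$ we have $y_0=\dot y_0^H\in Y$, and there is a surjection $h\colon\omega\to T_{y_0}$ such that the assignment $v_k\mapsto h(k)$ satisfies every formula in $H$.
\end{lemma}
\begin{proof}
For $(p,t)\in\PP\times\omega^{<\omega}$ with $|t|=n$, let $\pi(p,t)$ be the conjunction of all $\theta(v_0,\dots,v_{n-1})\in\cF$ such that $p\forces\theta(\dot\varepsilon\circ t)$. This formula is consistent, $\pi$ is order-preserving, and the trivial condition is sent to a trivial formula. Suppose that $\psi(v_0,\dots,v_{m-1})\in\QQ$ implies $\pi(p,t)$, where $m\geq n$. Then $p$ does not force that $\dot\varepsilon\circ t$ satisfies $\lnot\exists v_n\dots\exists v_{m-1}\,\psi$, for otherwise $\pi(p,t)$ would imply this formula and $\psi$ would be inconsistent. So there is $(p',t')\leq(p,t)$ such that $p'\forces\psi(\dot\varepsilon\circ t')$, and $\pi(p',t')$ implies $\psi$. Thus $\pi$ is a projection.

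It follows that every generic $H\subseteq\QQ$ is generated by the image of a generic filter $G\subseteq\PP\times\omega^{<\omega}$. Let $y$ and $\varepsilon$ be the interpretations of $\dot y$ and $\dot\varepsilon$, let $g\colon\omega\to\omega$ be the generic surjection, and let $h=\varepsilon\circ g$. Then $h$ maps onto $T_y$ and satisfies every formula in $H$.

The relations $h(i)\in h(j)$ and $h(i)=h(j)$ on $\omega$ can be read off from $H$. The statement that, for some $y_0\in Y$, they are the pullbacks of $x_{y_0}$ and of equality along a surjection $\omega\to\omega$ is $\mathbf\Sigma^1_1$. It holds in $M[G]$, and hence in $M[H]$. Let $\dot y_0$ name a witness. Then $T_{y_0}$ is isomorphic to $T_y$, so the two transitive sets are equal.
\end{proof}

\subsection{A hierarchy of closures}
For a generic $T$ and ordinals $\beta\in M$, define $K_\beta(\bar a)\subseteq T$ for all finite tuples $\bar a$ by recursion. We take unions at limit stages, and let
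\[K_{\beta+1}(\bar a)=\bigcup\{S\mid S\text{ is $\bar a$-definable and }S\subseteq K_\beta(\bar a\bar d)\text{ for some finite }\bar d\}.\]
This is a version of Deissler's rank \cite{Deissler}, with definable sets in place of orbits. For related ranks on Polish groups see \cite{Malicki,Allison}.

Quantifying over definable sets amounts to taking a disjunction over $\cF$. So by induction on $\beta$, for each length of $\bar a$ there is one formula which expresses $b\in K_\beta(\bar a)$ in every generic $T$. In particular $K_\beta(\bar a)$ is $\bar a$-definable, and so it is contained in $K_{\beta+1}(\bar a)$. Another induction shows that $K_\beta(\bar a)\subseteq K_\beta(\bar a')$ whenever every entry of $\bar a$ occurs in $\bar a'$. Since $\cF$ is a set, there is $\delta\in M$ such that $K_{\delta+1}=K_\delta$ in every generic $T$. Write $K=K_\delta$. Then:
\begin{equation}\label{eq:ext}
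\text{if $S$ is $\bar a$-definable and $S\not\subseteq K(\bar a)$, then $S\not\subseteq K(\bar a\bar d)$ for every $\bar d$.}
\end{equation}

\begin{lemma}\label{lem:closed}
If $\bar b$ is a finite tuple from $K_\beta(\bar a)$, then $K_0(\bar a\bar b)\subseteq K_\beta(\bar a)$.
\end{lemma}
\begin{proof}
We argue by induction on $\beta$, for all tuples. For $\beta=0$ we compose definitions, and the limit case holds because $\bar b$ is finite. Suppose that each $b_i$ is in $K_{\beta+1}(\bar a)$, and that $c$ is the unique solution of $\theta(\bar a,\bar b,\cdot)$. Choose $\bar a$-definable sets $S_i$ and a single tuple $\bar d$ such that $b_i\in S_i\subseteq K_\beta(\bar a\bar d)$. Let $S$ be the set of all $c'$ which are the unique solution of $\theta(\bar a,\bar b',\cdot)$ for some $\bar b'\in\prod_iS_i$. Then $S$ is $\bar a$-definable and $c\in S$. By the induction hypothesis $S\subseteq K_\beta(\bar a\bar d)$, so $c\in K_{\beta+1}(\bar a)$.
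\end{proof}

Call $S\subseteq T$ \emph{closed} if $K_0(\bar b)\subseteq S$ for every finite tuple $\bar b$ from $S$.

\begin{lemma}\label{lem:cases}
Every generic $T$ satisfies at least one of the following.
\begin{enumerate}
\item[(A)] There is $\bar a$ such that every finite subset of $T$ is contained in a closed $\bar a$-definable set $S\neq T$.
\item[(B)] $K(\bar a)\neq T$ for every finite tuple $\bar a$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that (B) fails. Let $\beta$ be least such that $K_\beta(\bar a)=T$ for some $\bar a$, and fix such a tuple. By \eqref{eq:H}, $\beta>0$. Given a finite $F\subseteq T$, there are $\gamma<\beta$, a tuple $\bar d$, and an $\bar a$-definable set $O$ with $F\subseteq O\subseteq K_\gamma(\bar a\bar d)$. If $\beta$ is a limit, take $O=K_\gamma(\bar a)$ for large enough $\gamma$. If $\beta$ is a successor, take a finite union of the sets appearing in the definition of $K_\beta(\bar a)$.

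Let $S=\bigcup\{K_0(\bar a\bar b)\mid\bar b\in O^{<\omega}\}$. This set is $\bar a$-definable and contains $F$. By Lemma~\ref{lem:closed} it is closed and contained in $K_\gamma(\bar a\bar d)$. The latter is not all of $T$, by the minimality of $\beta$.
\end{proof}

\subsection{Frames}
We will build the embedding from finite configurations, by repeatedly duplicating the upper part of a configuration over its lower part.

\begin{definition}
A \textbf{frame of height $k$} consists of a finite set $W$ of variables, each with a \emph{level} in $\{0,\dots,k\}$; a subset of the variables of positive level, called \emph{markers}; and a consistent formula $\varphi$ with free variables in $W$.

An \textbf{extension} of this frame is a frame of height $k+1$, obtained by adding new variables of level $k+1$, exactly one of which is a marker, and replacing $\varphi$ by a formula which implies it.

For $n<k$, a \textbf{doubling at $n$} is a frame of height $k$ of the following form. Its variables are those of level at most $n$ in $W$, together with two disjoint copies of the rest of $W$. Levels and markers are inherited. Its formula implies $j_0\varphi\wedge j_1\varphi$, where $j_0$ and $j_1$ are the two natural injections of $W$ into the new set of variables.
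\end{definition}

\begin{lemma}\label{lem:frames}
There is a family of frames, called \emph{good}, with the following properties.
\begin{enumerate}
\item Some frame of height $0$ is good.
\item Suppose that a good frame has formula $\varphi$, and $\psi$ is a consistent formula implying $\varphi$, possibly with more variables. Then the frame has a good extension whose formula implies $\psi$.
\item If $v$ is a marker of level $n+1$ in a good frame, then the frame has a good doubling at $n$ whose formula implies $j_0v\neq j_1v$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each length of $\bar u$ there is a formula $\chi(\bar u)$ stating that $\bar u$ witnesses (A).

\emph{Case A: some such $\chi(\bar u)$ is consistent.} Call a frame of height $k$ good if its variables of level $0$ are $\bar u$, and there are formulas $\sigma_0,\dots,\sigma_k$ such that $\varphi$ implies $\chi(\bar u)$ and, for each $m\leq k$, the following:
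\begin{quote}
the set $S_m$ defined by $\sigma_m(\bar u,\cdot)$ is closed, is not $T$, contains every variable of level at most $m$, and contains no marker of level $m+1$.
\end{quote}
For (1), take a solution of $\chi$ in a generic $T$, and let $\sigma_0$ define a proper closed set containing it. For (2), take a solution of $\psi$ in a generic $T$. Give the new marker a value outside $S_k$, and use $\chi$ to find $\sigma_{k+1}$ defining a proper closed set which contains the values of all the variables. This shows that the conjunction of $\psi$ with the requirements for goodness is consistent.

For (3), take a solution of $\varphi$, and let $\bar b$ be its restriction to the levels at most $n$. Since $K_0(\bar b)\subseteq S_n$, the value of $v$ is not in $K_0(\bar b)$. The set of values taken by $v$ in the solutions of $\varphi$ extending $\bar b$ is $\bar b$-definable, so it is not a singleton. Hence $j_0\varphi\wedge j_1\varphi\wedge j_0v\neq j_1v$ is consistent. The two copies share $\bar u$, so the same formulas $\sigma_m$ witness that this doubling is good.

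\emph{Case B: no such $\chi$ is consistent.} By Lemma~\ref{lem:cases}, every generic $T$ satisfies (B). Call a frame good if there is a linear order of its variables, along which levels do not decrease, such that $\varphi$ implies $w\notin K(\bar p_w)$ for every marker $w$. Here $\bar p_w$ lists the predecessors of $w$. The empty frame gives (1). For (2), put the additional variables of $\psi$ at the end of the order, followed by the new marker. By (B), any solution of $\psi$ can be extended by a suitable value for this marker.

For (3), order the variables of the doubling by replacing each $w$ of level above $n$ by $j_0w$ followed by $j_1w$. Let the new formula be the conjunction of $j_0\varphi$, $j_1\varphi$, and the requirements for goodness in this order. It implies $j_0v\neq j_1v$, because $j_0v$ precedes the marker $j_1v$ and every entry of a tuple $\bar a$ belongs to $K(\bar a)$. It remains to see that it is consistent.

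Take a solution of $\varphi$ in a generic $T$, and keep its values on the levels at most $n$. The markers on these levels have the same predecessors as before, so their requirements hold. We assign the remaining values in increasing order, making sure that for each $d<2$ the values chosen for the $d$th copy extend to a solution of $\varphi$. Suppose that we reach $j_dw$. Let $\bar a$ be the values given to $j_d\bar p_w$, and let $S$ be the set of values taken by $w$ in the solutions of $\varphi$ which assign $\bar a$ to $\bar p_w$. Then $S$ is non-empty and $\bar a$-definable. If $w$ is not a marker, choose any element of $S$. If $w$ is a marker, then $S$ is disjoint from $K(\bar a)$ by goodness. By \eqref{eq:ext} we can choose an element of $S$ outside $K(\bar a\bar d)$, where $\bar d$ lists all the values chosen so far. This meets the requirement for $j_dw$.
\end{proof}

\subsection{Proof of the dichotomy}
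Let $\Omega=2^{\omega\times\omega}$, and let $\Omega_k$ be the closed set of pairs $(z,z')\in\Omega^2$ such that $z_n=z'_n$ for all $n<k$. The next lemma is essentially Shani's generic dichotomy for $E_3$ \cite{Shani24}. We include a proof of the form that we need.

\begin{lemma}\label{lem:myc}
Let $f\colon\Omega\to Y$ be a continuous homomorphism from $E_3$ to $E$, and let $F=\{(z,z')\mid f(z)\mathrel Ef(z')\}$. If $F\cap\Omega_k$ is meagre in $\Omega_k$ for every $k$, then there is a continuous embedding of $E_3$ into $E$.
\end{lemma}
\begin{proof}
For each $k$ fix a decreasing sequence of dense open sets $U_{k,l}\subseteq\Omega_k$ whose intersection is disjoint from $F$. We construct integers $0=N_0<N_1<\dots$ and, for $s\in2^{l+1}$, functions $w_s\colon(N_{l+1}\times N_{l+1})\setminus(N_l\times N_l)\to2$. We require the following for all $s,s'\in2^{l+1}$ and $p,p'\colon N_l\times N_l\to2$.
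\begin{enumerate}
\item[(a)] If $s\res(n+1)=s'\res(n+1)$, then $w_s$ and $w_{s'}$ agree on column $n$.
\item[(b)] If $s$ and $s'$ first differ at $k$, and $p,p'$ agree on the columns below $k$, then every pair in $\Omega_k$ extending $(p\cup w_s,p'\cup w_{s'})$ lies in $U_{k,l}$.
\item[(c)] If $s\neq s'$, then the basic open sets given by $p\cup w_s$ and $p\cup w_{s'}$ have disjoint images under $f$.
\end{enumerate}
At stage $l$ there are finitely many instances of (b) and (c). We treat them one at a time, enlarging the square and preserving (a). If $s$ and $s'$ first differ at $k$, the current approximations to $w_s$ and $w_{s'}$ agree on the columns below $k$, so the instance describes a non-empty open subset of $\Omega_k$. This set meets $U_{k,l}$ and contains a pair outside $F$, at which $f$ takes distinct values. So we can meet the instance by extending $w_s$ and $w_{s'}$ to a larger square, with agreement on the columns below $k$. For any other $t$, we copy column $n$ of $w_t$ from $w_s$ or $w_{s'}$ if $t\res(n+1)$ is an initial segment of $s$ or $s'$ respectively, and otherwise we pad it with zeros.

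Let $s^z_l=\tup{z_0(l),z_1(l-1),\dots,z_l(0)}$ and $g(z)=\bigcup_lw_{s^z_l}$. Then $g$ is continuous, and $f\circ g$ is injective by (c). By (a), $g$ is a homomorphism from $E_3$ to itself, and it sends pairs in $\Omega_k$ to pairs in $\Omega_k$. Suppose that $z$ and $z'$ are not $E_3$-equivalent, and let $k$ be the first column on which they differ infinitely often. Replacing $z'$ by an equivalent point, we may assume that $(z,z')\in\Omega_k$. For infinitely many $l$ the strings $s^z_l$ and $s^{z'}_l$ first differ at $k$. By (b), $(g(z),g(z'))$ lies in every $U_{k,l}$, and so outside $F$. Thus $f\circ g$ is the required embedding.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embed}]
As in the definition of the graph $G_0$ \cite{KST}, fix $c(i)\leq i$ and $s_i\in2^i$ for $i<\omega$, such that for every $n$ and every $s\in2^{<\omega}$ there are infinitely many $i$ with $c(i)=n$ and $s\subseteq s_i$. Each set $I_n=c^{-1}(n)$ is infinite. We identify $\Omega$ with $2^\omega$ by regarding $I_n$ as the $n$th column. Let $\tup{D_i\mid i<\omega}$ enumerate the dense open subsets of $\QQ$ in $M$.

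\smallskip\noindent\emph{The construction.}
We build good frames $\cW_i$ of height $i+1$, with variables $W_i$ and formula $\varphi_i$. The frame $\cW_0$ is a good extension of a good frame of height $0$. The frame $\cW_{i+1}$ will be an extension of a doubling of $\cW_i$ at $c(i)$, which gives maps $j^i_0,j^i_1\colon W_i\to W_{i+1}$. So a variable of $W_i$ has an \emph{image along $z$} in each later frame, obtained by applying $j^i_{z(i)}$, $j^{i+1}_{z(i+1)}$, and so on. Let $\mu_i\in W_i$ be the new marker of $\cW_i$, which has level $i+1$. Let $\nu_i\in W_i$ be the image of $\mu_{c(i)}$ along $s_i$, a marker of level $c(i)+1$.

For $s\in2^i$ we also choose a bijection $\iota_s$ from $W_i$ onto an initial segment of $v_0,v_1,\dots$. We require:
\begin{enumerate}
\item[(i)] $\iota_{s^\frown d}\circ j^i_d=\iota_s$ for all $s\in2^i$ and $d<2$;
\item[(ii)] $\varphi_{i+1}$ implies $j^i_0\nu_i\neq j^i_1\nu_i$;
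\item[(iii)] $\varphi_{i+1}$ decides every atomic formula in the variables $j^i_0W_i\cup j^i_1W_i$;
\item[(iv)] $\iota_s\varphi_{i+1}\in D_i$ for all $s\in2^{i+1}$.
\end{enumerate}
Given $\cW_i$, apply Lemma~\ref{lem:frames}(3) to $\nu_i$, and enumerate the variables of the doubling in $2^{i+1}$ ways satisfying (i). Strengthen its formula to obtain (iii), and then once for each $s\in2^{i+1}$ to obtain (iv). Whenever new variables appear, append them to every one of the enumerations. Finally, apply Lemma~\ref{lem:frames}(2) to the resulting formula, and append the remaining new variables. This gives $\cW_{i+1}$.

For $z\in2^\omega$, the formulas $\iota_{z\res i}\varphi_i$ form a decreasing sequence in $\QQ$, which generates a generic filter $H_z$. Let $f(z)=\dot y_0^{H_z}$ and $T_z=T_{f(z)}$, and let $h^z\colon\omega\to T_z$ be given by Lemma~\ref{lem:proj}. Each dense open set is met at a stage which does not depend on $z$. So $f$ is continuous, and so is the map sending $z$ to the pullbacks of $\in$ and $=$ along $h^z$.

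Composing $\iota_{z\res i}$ with $h^z$ gives a solution $h^z_i\colon W_i\to T_z$ of $\varphi_i$. We have $h^z_i=h^z_{i+1}\circ j^i_{z(i)}$, and the ranges of the maps $h^z_i$ cover $T_z$.

\smallskip\noindent\emph{The map $f$ is a homomorphism.}
Suppose that $z\mathrel{E_3}z'$. Call $w\in W_i$ \emph{common} if its images along $z$ and along $z'$ coincide in every later frame. The images of a common variable are common. For each $m$, the points $z$ and $z'$ agree at all large $i$ with $c(i)<m$, while if $c(i)\geq m$ then $j^i_0$ and $j^i_1$ agree on the variables of level $m$. So for all large $i$, every variable of level $m$ in $W_i$ is common. In particular, the images of any variable along $z$, or along $z'$, are eventually common.

Consider the set of pairs $(h^z_i(w),h^{z'}_i(w))$, where $i<\omega$ and $w\in W_i$ is common. Its domain is $T_z$ and its range is $T_{z'}$. Any two of these pairs come from common variables in a single frame, so by (iii) this relation preserves $=$, $\in$ and their negations. It is therefore an isomorphism between transitive sets, and hence the identity. We conclude that $T_z=T_{z'}$, that is, $f(z)\mathrel Ef(z')$, and also that
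\begin{equation}\label{eq:common}
h^z_i(w)=h^{z'}_i(w)\quad\text{for every common }w\in W_i.
\end{equation}

Let $m_k(z)=h^z_k(\mu_k)\in T_z$. Suppose that $i\in I_k$, that $s_i\subseteq z$, and that $z'$ differs from $z$ exactly at $i$. Every variable of $W_{i+1}$ is then common, so $h^z_{i+1}=h^{z'}_{i+1}$ by \eqref{eq:common}. This map takes the values $m_k(z)$ and $m_k(z')$ at $j^i_{z(i)}\nu_i$ and $j^i_{z'(i)}\nu_i$, respectively. By (ii),
\begin{equation}\label{eq:flip}
m_k(z)\neq m_k(z').
\end{equation}

\smallskip\noindent\emph{The pullback of $E$ is meagre.}
Let $F$ be as in Lemma~\ref{lem:myc}, and suppose that $F\cap\Omega_k$ is not meagre in $\Omega_k$. Let $J=\bigcup_{n<k}I_n$. By the choice of the strings $s_i$, comeagrely many $u\in2^J$ have the following property: for every finite partial function $r$ from $\omega\setminus J$ to $2$, there is $i\in I_k$ above the domain of $r$ such that $s_i$ is compatible with $u\cup r$.

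By the Kuratowski--Ulam theorem, there are $u$ with this property and a countable transitive set $T$ such that $T_{u\cup w}=T$ for a non-meagre set of $w\in2^{\omega\setminus J}$. Since $T$ is countable, there is $t\in T$ such that the analytic set
\[B=\{w\in2^{\omega\setminus J}\mid T_{u\cup w}=T\text{ and }m_k(u\cup w)=t\}\]
is not meagre. So $B$ is comeagre in the basic open set given by some $r$. Choose $i$ for this $r$ as above. The set of $w\supseteq r$ with $s_i\subseteq u\cup w$ is non-empty and open, and changing the value at $i$ is a homeomorphism of this set. It therefore contains two members of $B$ which differ exactly at $i$. This contradicts \eqref{eq:flip}.

So Lemma~\ref{lem:myc} applies to $f$, and the proof is complete.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
The alternatives exclude each other, since $E_3$ is not essentially countable. If $E$ is not essentially countable, then Proposition~\ref{prop:GH} provides the hypothesis of Theorem~\ref{thm:embed}, which gives the embedding.
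\end{proof}

\section{Generalisation and applications}\label{sec:general}
The proof identifies essential countability with a property of intermediate models. In particular, this property does not depend on the choice of invariants in Lemma~\ref{lem:inv}.

\begin{theorem}
Let $E$ be a Borel equivalence relation on $Y$ which is classifiable by countable structures, with invariants $T_y$ as in Lemma~\ref{lem:inv}. The following are equivalent.
\begin{enumerate}
\item $E$ is essentially countable.
\item $E_3$ is not Borel reducible to $E$.
\item $V(T_y)\models\AC$ for every $y\in Y$ in every generic extension.
\item For every $y\in Y$ in an extension by one Cohen real, $V(T_y)=V[r]$ for some real $r$.
\end{enumerate}
\end{theorem}
\begin{proof}
We have already noted that (1) implies (2), and (2) implies (3) by Theorem~\ref{thm:embed}. Assume (3), and let $y$ belong to a Cohen extension. Then $T_y$ is coded by a set of ordinals in $V(T_y)$. By \cite[Lemma~4.5]{KS}, a set of ordinals added by a countable forcing generates the same model over $V$ as some subset of $\omega$. This gives (4). Finally, every extension by a countable forcing is contained in a Cohen extension, and $V[r]\models\AC$. So (4) implies (1) by Proposition~\ref{prop:GH}.
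\end{proof}

The seventh dichotomy for arbitrary closed subgroups of $S_\infty$ is a special case of the Main Theorem.

\begin{corollary}
Let $E$ be a Borel equivalence relation on a Polish space which is Borel reducible to the orbit equivalence relation of a Borel action of a closed subgroup of $S_\infty$. Then either $E$ is essentially countable, or $E_3$ embeds continuously into $E$. This applies to the isomorphism relation on the countable models of any $\mathcal L_{\omega_1\omega}$-sentence, whenever that relation is Borel.\qed
\end{corollary}

Hjorth \cite{Hjorth02} proved that if a continuous action of a Polish group $G$ on a Polish space has a Borel orbit equivalence relation, then either this relation is classifiable by countable structures, or a turbulent Polish $G$-space embeds into the space continuously and equivariantly. Together with the Main Theorem, this gives a statement about all Polish groups.

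\begin{corollary}
Suppose that a Polish group $G$ acts continuously on a Polish space $Y$, and that the orbit equivalence relation $E$ is Borel. Then $E$ is essentially countable, or $E_3$ embeds continuously into $E$, or a turbulent Polish $G$-space embeds continuously and equivariantly into $Y$.\qed
\end{corollary}

\begin{remark}
Neither hypothesis of the Main Theorem can be dropped. The relation $E_1$ of eventual equality of sequences of reals is Borel and not essentially countable, and it follows from \cite{KL} that $E_3$ is not Borel reducible to it. Isomorphism of countable abelian $p$-groups is not Borel \cite{FS}, and hence not essentially countable, but not even $E_0$ is Borel reducible to it \cite{HK95}.
\end{remark}

\end{document}
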